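\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\rl}{\rightleftharpoons}
\newcommand{\cU}{\mathcal U}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dist}{\operatorname{dist}}

\title{Failure of the discrete-to-continuum limit for\\ nonlinear reaction-diffusion systems\\ with detailed balance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the standard discrete models of a mass-action reaction-diffusion system with detailed balance need not have a deterministic continuum limit. For a network of ten species on the torus, the lattice systems of Heinze, Mielke, and Stephan, started from the cell averages of one positive $C^k$ datum, approach different solutions along even and along odd mesh numbers. For the same network and a positive analytic datum, the reaction-diffusion master equation violates the law of large numbers, although the number of particles per cell diverges at a high polynomial rate. After a finite time its macroscopic state follows one of two separated alternatives, each with probability $1/2$. All limits are weak solutions, satisfy the energy-dissipation balance, and are smooth except at one space-time point. The proof uses barriers that control the discrete evolutions through a singularity of the continuous one.
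\end{abstract}

\section{Introduction}

This paper asks whether a reaction-diffusion system with mass-action kinetics is the limit of its discrete models. We consider finitely many species with diffusion coefficients $\delta_i>0$ and finitely many reversible reactions with stoichiometric vectors $\alpha^r,\beta^r\in\mathbb N_0^I$. On $\T=\mathbb R/2\pi\mathbb Z$ the concentrations solve
\begin{equation}\label{eq:RDS}
 \partial_tu_i=\delta_i\partial_x^2u_i+f_i(u),\qquad
 f(u)=\sum_r\kappa_r\big(u^{\alpha^r}-u^{\beta^r}\big)(\beta^r-\alpha^r),\qquad u(0)=u_0,
\end{equation}
where $\kappa_r>0$ and $u^\alpha=\prod_iu_i^{\alpha_i}$. Forward and backward rate constants agree, so detailed balance holds with the equilibrium $(1,\dots,1)$, and \eqref{eq:RDS} is a gradient flow of the Boltzmann entropy \cite{Mie11,MPPR17}.

There are two standard discrete versions of \eqref{eq:RDS} on $N$ cells. The first is the lattice system
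\begin{equation}\label{eq:lattice}
 \dot u^N_{i,k}=\delta_i(\Delta_Nu^N_i)_k+f_i(u^N_k).
\end{equation}
Heinze, Mielke, and Stephan \cite{HMS25} proved that its gradient structure converges to that of \eqref{eq:RDS}, and that subsequences of its solutions converge to solutions satisfying the energy-dissipation balance. They need either an $L^\infty$ bound or a restriction on the reaction orders, essentially to $1+2/d$ in dimension $d$. The second is the reaction-diffusion master equation, a reversible Markov process with about $V$ particles per cell. Laws of large numbers for it go back to \cite{ArTh80,Blo92} and rest on bounded solutions of the limit equation. A route to this limit through gradient structures is developed in \cite{MSW23}.

Both models converge as long as \eqref{eq:RDS} has a classical solution. Such solutions are global for quadratic reactions with control of mass \cite{CGV19,Sou18,FMT20}. Beyond quadratic growth, Pierre and Schmitt \cite{PiSc97,PiSc23} found blow-up for mass-dissipating nonlinearities that do not come from reversible networks. For all networks with detailed balance, Fischer constructed global renormalized solutions and proved weak-strong uniqueness \cite{Fis15,Fis17}. The recent account \cite{AKT26} lists global regularity and unconditional uniqueness as open.

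Whatever the answers to these two questions, one may hope that the discrete models identify the physical solution. They are well posed for all times, and they carry the thermodynamic structure of \eqref{eq:RDS}. Our two main results show that this hope fails.

Theorem~\ref{thm:lattice} concerns \eqref{eq:lattice}, started from the cell averages of a fixed positive and regular datum. The solutions converge up to a time $T$. Afterwards, even and odd $N$ lead to macroscopically different concentrations. Thus the passage to subsequences cannot be avoided in an extension of \cite{HMS25} to general networks.

Theorem~\ref{thm:master} concerns the master equation. Its law of large numbers holds up to the time $T$. Afterwards, the macroscopic state is decided by a fair coin, which is the sign of an equilibrium-size fluctuation of order $(NV)^{-1/2}$.

Such results require blow-up of the classical solution and non-uniqueness after it, and we obtain both on the way. Non-uniqueness alone, however, does not prevent a given approximation from converging. The difficulty is to follow the prescribed discrete evolutions into and out of the singularity, with enough precision to say which continuation each of them takes.

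Lack of selection is known for transport equations with prescribed rough velocity fields \cite{CCS20,CCS23}. Random zero-noise limits are classical for non-Lipschitz ordinary differential equations \cite{BaBa82}. Under the name of spontaneous stochasticity, they are predicted for thermal noise in turbulence \cite{BMEG24}. Here the equation is autonomous, polynomial, and dissipative, and the data are regular. Three ingredients of the construction have predecessors. Explicit self-similar profiles that strictly dissipate mass are the idea of \cite{PiSc97}. Storing a signed quantity as the difference of two mutually annihilating species is standard in molecular programming \cite{OiKl11}. Invasion by a bistable front is classical \cite{ArWe78}.

Section~\ref{s:strategy} explains the mechanism, Section~\ref{s:models} defines the models, and Section~\ref{s:results} states the results. Section~\ref{s:sign} constructs the network and proves that it detects the sign of a small error. Section~\ref{s:nonconv} computes this error for both models. The appendices contain the blow-up profile and the barrier lemma.

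\section{Abstract strategy}\label{s:strategy}

\subsection{From a discretization error to a macroscopic event}

Suppose that two species $A,B$ diffuse at the same speed and are only created and destroyed in pairs. Then $A-B$ solves the heat equation, regardless of all reaction rates. If the annihilation is fast, $A$ and $B$ are close to the positive and negative parts of $A-B$. We use three such pairs.

The first two pairs store heat solutions with a single common zero $(T,0)$. They tell the network its position relative to this point. With this information, two species $E_1,E_2$ with different diffusion coefficients are converted into each other so that they blow up at $(T,0)$. Their large chemical potential drives all other reactions.

The third pair stores a heat solution that vanishes to high order at $(T,0)$. In a discrete model it has a small value $\sigma\neq0$ there. At a scale determined by $|\sigma|$, which we call the \emph{neck}, this error stops the blow-up. If $\sigma>0$, it also ignites a bistable species $Z$, whose front then spreads from the neck to macroscopic distances. If $\sigma<0$, the species $Z$ stays small everywhere.

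\subsection{Non-convergence of the discrete models}

The number $\sigma$ is a linear functional of a discrete heat flow, so it can be computed. On the lattice it is an aliasing error, and we choose the datum so that its sign is $(-1)^N$. For the master equation it is an asymptotically Gaussian martingale. The noise in single cells is in general much larger than $\sigma$. Near $(T,0)$, however, the annihilation has removed almost all particles of the third pair, and with them the source of this noise.

\section{Models for the reaction-diffusion system}\label{s:models}

\subsection{Continuous-space system}

We write $|x|$ for the distance from $x\in\T$ to $0$. The energy and the entropy production are
\begin{align*}
 \mathcal E(u)&=\int_\T\sum_i(u_i\log u_i-u_i+1)\dd x,\\
 \mathcal P(u)&=\int_\T\Big(\sum_i\delta_i\frac{|\partial_xu_i|^2}{u_i}+\sum_r\kappa_r(u^{\alpha^r}-u^{\beta^r})\log\frac{u^{\alpha^r}}{u^{\beta^r}}\Big)\dd x .
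\end{align*}

\begin{definition}[Solutions with one singular point]\label{def:U}
Given $T>0$, let $\cU(u_0)$ be the set of distributional solutions $u\in C([0,2T];L^1)$ of \eqref{eq:RDS} with the following properties. Away from $(T,0)$, the function $u$ is continuous and strictly positive, and smooth for $t>0$. All monomials $u^{\alpha^r},u^{\beta^r}$ are integrable on $(0,2T)\times\T$. For all $t_1<t_2$,
\begin{equation}\label{eq:EDB}
 \mathcal E(u(t_2))+\int_{t_1}^{t_2}\mathcal P(u)\dd t=\mathcal E(u(t_1)).
\end{equation}
For a distinguished species $Z$ we set
\[
 \cU^+=\{u\in\cU(u_0): Z\ge\tfrac17\text{ where }|x|^2<t-T\},\qquad
 \cU^-=\{u\in\cU(u_0): Z\le\tfrac1{20}\}.
\]
\end{definition}

With their diffusive and mass-action fluxes, these functions are continuum EDB solutions in the sense of \cite{HMS25}. They all coincide on $[0,T)$, by uniqueness of bounded solutions. The sets $\cU^+$ and $\cU^-$ have positive distance in $L^1((0,2T)\times\T)$. Below, $\dist$ refers to this norm.

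\subsection{Lattice system}

The cells are $[2\pi k/N,2\pi(k+1)/N)$, $k\in\mathbb Z/N\mathbb Z$, with centres $x_k$. We identify lattice functions with piecewise constant functions on $\T$. We write $\nabla_N$ for the forward difference quotient and put $(\Delta_Nv)_k=(N/2\pi)^2(v_{k+1}-2v_k+v_{k-1})$. System \eqref{eq:lattice} is the scheme of \cite{HMS25} for a constant reference concentration. We always start it from the cell averages of $u_0$, which are well prepared in the sense of that paper.

\subsection{Master equation}

Let $\mathsf n_{i,k}$ be the number of particles of species $i$ in cell $k$, and put $u^N=\mathsf n/V$. Each particle jumps to each neighbouring cell at rate $\delta_i(N/2\pi)^2$. In each cell, the reaction $\alpha^r\to\beta^r$ fires at rate
\[
 \kappa_rV^{1-|\alpha^r|_1}\prod_i\mathsf n_{i,k}(\mathsf n_{i,k}-1)\cdots(\mathsf n_{i,k}-\alpha^r_i+1),
\]
and likewise for the reverse reaction. The product of Poisson laws with mean $V$ is reversible and has finite mean jump rate, so the process does not explode. Initially the $\mathsf n_{i,k}$ are independent Poisson variables whose means are $V$ times the cell averages of $u_0$.

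Below we have $V\le N^m$ for a fixed $m$. The number of firings of each of the $O(N)$ jump channels can be written as $\mathsf Y(\int_0^t\text{rate})$, with independent unit Poisson processes $\mathsf Y$ \cite[Ch.~6]{EtKu86}. By Chernoff's bound and a union bound, the event
\begin{equation}\label{eq:clocks}
 |\mathsf Y(b)-\mathsf Y(a)-(b-a)|\le N^{1/2}\big(1+\sqrt{b-a}\big)\quad\text{for all channels and }0\le a\le b\le N^{m+5}
\end{equation}
has probability tending to one. By a \emph{trajectory} we mean either a path of the master equation on this event or a solution of \eqref{eq:lattice}. In the second case we put $V=\infty$.

\section{Main results}\label{s:results}

Fix $\delta>0$ with $\delta\ne1$, and an even integer $m\ge50$. In Section~\ref{s:sign} we construct a time $T>0$ and a network of the form \eqref{eq:RDS} with ten species. One species has diffusion coefficient $\delta$, and the others have diffusion coefficient $1$. Both theorems refer to this network.

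\begin{theorem}[Divergence of the lattice scheme]\label{thm:lattice}
There is a strictly positive $u_0\in C^{m-6}(\T)$ whose classical solution exists on $[0,T)$ and blows up at $T$, and for which the following holds. The solutions $u^N$ of \eqref{eq:lattice} converge to the classical solution in $L^1((0,T)\times\T)$. They form a precompact sequence in $L^1((0,2T)\times\T)$, and
\[
 \dist(u^N,\cU^+)\to0\ \text{ along even }N,\qquad \dist(u^N,\cU^-)\to0\ \text{ along odd }N.
\]
In particular, $u^N$ does not converge.
\end{theorem}

\begin{theorem}[Failure of the law of large numbers]\label{thm:master}
There is a strictly positive, real-analytic $u_0$ whose classical solution exists on $[0,T)$ and blows up at $T$, and for which the following holds whenever $N^{50}\le V=V_N\le N^m$. The concentrations $u^N$ of the master equation converge in probability to the classical solution in $L^1((0,T)\times\T)$. For every sufficiently small $\eps>0$,
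\[
 \lim_{N\to\infty}\mathbb P\big(\dist(u^N,\cU^+)<\eps\big)=\lim_{N\to\infty}\mathbb P\big(\dist(u^N,\cU^-)<\eps\big)=\frac12 .
\]
In particular, no subsequence has a deterministic limit in $L^1((0,2T)\times\T)$.
\end{theorem}

\begin{remark}[Scope]
Theorem~\ref{thm:lattice} holds on $\T^d$ for every $d$, by taking data that depend on one variable. The singular point then becomes a hyperplane. The condition $\delta\ne1$ is necessary there. For equal diffusion coefficients the entropy density obeys a maximum principle, so \eqref{eq:lattice} is uniformly bounded and converges.

The network exchanges matter with a reservoir through reactions such as $X\rl\emptyset$, which are admitted in \cite{HMS25,Fis15}. Its reaction orders are large, and we do not estimate them. The data are specially chosen, and we make no claim about generic data.
\end{remark}

\section{Proof of sign detection}\label{s:sign}

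We put $\tau=T-t$ and assume $T\le1$. The time $T$ is fixed last. In this section, constants do not depend on $T$, $N$, or the number $\sigma$ introduced below. We write $a\asymp b$ if $a/b$ lies between two positive constants. Further,
\[
 L=\partial_t-\partial_x^2,\qquad L_1=L,\qquad L_2=\partial_t-\delta\partial_x^2 .
\]

\subsection{The gauge and the blow-up profile}

Let $s(x)=2(1-\cos x)\asymp|x|^2$. Then $s\le|x|^2$, $s''=2-s$, and $(s')^2=s(4-s)$. The heat solutions
\[
 w_1=e^\tau\sin x,\qquad w_2=e^\tau\cos x-1
\]
vanish simultaneously only at $(t,x)=(T,0)$. We define the gauge $h=(w_1^{2m}+w_2^m)^{1/m}$. It is smooth away from this point, and
\begin{equation}\label{eq:gauge}
 h\asymp|\tau|+s,\qquad(\tau,s)=\big(w_2+\tfrac12w_1^2,\ w_1^2\big)+O(h^2).
\end{equation}
Put $(d_1,d_2,d_3)=(\frac12,1,m)$. For $j=1,2$ we have $|\partial_t^a\partial_x^bw_j|\le Ch^{d_j-a-b/2}$. Hence $|\partial_t^a\partial_x^bh|\le Ch^{1-a-b/2}$.

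The next lemma is proved in Appendix~\ref{app:profile}. It is the only place where $\delta\ne1$ is used. In it and below, $\bar\imath=3-i$.

\begin{lemma}[Blow-up profile]\label{lem:profile}
There are $n\in\mathbb N$, $\eta>0$, an even $p\ge\max\{3n+3,12\}$, and positive smooth functions $e_i,k_i^*$ $(i=1,2)$ of $(\tau,s)\in[0,\infty)^2\setminus\{0\}$ with the following properties. With $\gamma=3/p$, the functions $e_i$ and $k_i^*$ are homogeneous of degrees $-\gamma$ and $n\gamma-1$, respectively. For $\tau\ge0$ and small $s=s(x)$,
\begin{equation}\label{eq:profile}
 -(n+1)k_i^*e_i^{n+1}+nk_{\bar\imath}^*e_{\bar\imath}^{n+1}-L_ie_i\ge\tfrac\eta4(\tau+s)^{-1-\gamma}.
\end{equation}
\end{lemma}

All terms in \eqref{eq:profile} are $O(h^{-1-\gamma})$. We can therefore fix $\eps_1>0$ such that \eqref{eq:profile} persists with $\eta/8$ in place of $\eta/4$ after two changes: each of the first two terms is perturbed by a relative error of at most $4\eps_1$, and $2\eps_1e_i^{n+2}h^{(n+1)\gamma-1}$ is subtracted from the left-hand side.

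The vector $z=h^{-m}\big(w_1^{2m},(w_2^+)^m,(w_2^-)^m\big)$ lies on the two edges $\{z_2z_3=0\}$ of the standard simplex $\triangle\subset\mathbb R^3$. It determines $w_1^2/h$ and $w_2/h$ continuously. By \eqref{eq:gauge} and continuous extension, there are positive $\Phi_i\in C(\triangle)$ such that
\begin{equation}\label{eq:Phi}
 k_i^*=h^{n\gamma-1}\big(\Phi_i(z)+o(1)\big)\qquad\text{as }h\to0,\ \tau\ge0.
\end{equation}
The Bernstein polynomials of $\Phi_i$ are homogeneous, have positive coefficients, and converge uniformly on $\triangle$. We fix such polynomials $P_1,P_2$, of a common degree $l$, with $|P_i/\Phi_i-1|\le\eps_1$ on $\triangle$.

\subsection{The network}

The species are $E_1,E_2,R,Z$ and $A_j,B_j$ for $j=1,2,3$. We use the same letters for their concentrations. The species $E_2$ has diffusion coefficient $\delta$. Set
\begin{gather*}
 \Sigma_j=A_j+B_j,\qquad W_j=A_j-B_j,\qquad \Pi=\Sigma_1^{2m}+A_2^m+B_2^m+\Sigma_3,\\
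 k_i=R^{p-3n+pml}P_i(\Sigma_1^{2m},A_2^m,B_2^m).
\end{gather*}
The table lists reactions $\alpha\rl\beta$ together with a factor. The net flux is this factor times $u^\alpha-u^\beta$.
\[
\begin{array}{ll}
 \text{reaction}&\text{factor}\\\hline
 (n+1)E_i\rl nE_{\bar\imath}&k_i\\
 E_i\rl\emptyset&\eps_1E_i^{n+1}R^{p-3n-3}\\
 E_1\rl R&R^{p-1}\\
 R\rl\emptyset&E_1\Pi R^{p+pm-2}\\
 A_j+B_j+pm\,E_1\rl\emptyset\qquad&\Pi^3R^{p(d_j+1)+1}\\
 E_1\rl Z&\Lambda R^{p-3}\big(\theta^2/8+Z^2+A_3R^{pm}\big)\\
 Z+E_1\rl\emptyset&\Lambda R^{p-3}(\theta+Z^2)
\end{array}
\]
The constants $\Lambda\ge1$ and $0<\theta\le1/20$ are fixed in Section~\ref{ss:after}. Every factor is a polynomial with positive coefficients. Its monomial $\kappa u^\mu$ stands for the reaction $\alpha+\mu\rl\beta+\mu$ with rate constant $\kappa$. Thus the network has the form \eqref{eq:RDS}. No reaction changes any $W_j$.

Let $m'=m+\frac1{2p}$, and let $\eps_2>0$ be the constant fixed in Section~\ref{ss:before}. Evaluating all right-hand sides at $t=0$, we define the initial datum by
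\begin{equation}\label{eq:data}
\begin{gathered}
 E_i=2e_i,\qquad R=h^{-1/p},\qquad Z=\theta/6,\qquad \Sigma_3=h^{m'},\qquad W_3=\phi,\\
 \Sigma_j=\big(w_j^2+\tfrac14\eps_2^2h^{2d_j}\big)^{1/2},\qquad W_j=w_j\qquad(j=1,2).
\end{gathered}
\end{equation}
Here $\phi$ is any continuous function with $|\phi|\le h^{m'}/8$. The datum is strictly positive, and it is analytic if $\phi=0$.

For $\sigma\in\mathbb R$ we consider the hypothesis
\begin{equation}\label{eq:H}
 |W_1-w_1|,\ |W_2-w_2|\le N^{-3/2},\qquad |W_3-\sigma|\le\tfrac14\max\{|\sigma|,h^{m'}\}.
\end{equation}
For trajectories, functions of $x$ are evaluated at the cell centres.

\begin{proposition}[Sign detection]\label{prop:sign}
There are $\eps_2,\Lambda,\theta,T,C_*>0$ such that the following holds for large $N$. Suppose that
\begin{equation}\label{eq:sigma}
 N^{-m}\le|\sigma|\le N^{-1},\qquad V|\sigma|^{3/2}\ge N^{10}.
\end{equation}
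Let a trajectory start within $1/N$ of the cell averages of \eqref{eq:data} and satisfy \eqref{eq:H} on $[0,t_1]$, where $t_1\le2T$. Then on $[0,t_1]$, with $H=h+|\sigma|^{1/m}$,
\begin{equation}\label{eq:bounds}
\begin{gathered}
 u_i^N\le C_*H^{-\gamma},\qquad E_1\ge H^{-\gamma}/C_*,\qquad (u^N)^{\alpha^r}+(u^N)^{\beta^r}\le C_*H^{-1-\gamma},\\
 \Sigma_1,\Sigma_2\le C_*,\qquad\Sigma_3\le C_*(h^m+|\sigma|).
\end{gathered}
\end{equation}
If $\sigma<0$, then $Z\le1/20$. If $\sigma>0$, then $Z\ge1/7$ where $|x|^2\le t-T$.
\end{proposition}

The proof occupies the rest of this section. We split the time interval at $T-\rho$, where
\[
 \rho=|\sigma|^{1/m}/\eps_2
\]
is the scale of the neck. In each part we use a gauge $g\asymp H$, and we put $r=g^{-1/p}$. The barriers will ensure
\begin{equation}\label{eq:sizes}
 E_1\asymp r^3,\quad E_2\le Cr^3,\quad R\asymp r,\quad\Sigma_j\le Cg^{d_j},\quad\Pi\asymp g^m,\quad Z\le C.
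\end{equation}
Counting powers in the table, we then find $k_i\le Cr^{p-3n}$ and
\begin{align}
 f_{E_i}&=-(n+1)k_iE_i^{n+1}+nk_{\bar\imath}E_{\bar\imath}^{n+1}-\eps_1E_i^{n+2}R^{p-3n-3}+O(r^{p+2}),\label{eq:fE}\\
 f_R&=E_1R^{p-1}(1-\Pi R^{pm})+O(r^{p+1}),\label{eq:fR}\\
 f_{A_j}=f_{B_j}&=-a_jA_jB_j+O(g^{2m-2}),\qquad a_j\asymp g^{-d_j-1-1/p},\label{eq:fA}\\
 f_Z&=\Lambda E_1R^{p-3}\big(\theta^2/8+Z^2-Z^3-\theta Z+A_3R^{pm}+O(r^{-3})\big).\label{eq:fZ}
\end{align}
The explicit terms in \eqref{eq:fE} are $O(r^{p+3})=O(g^{-1-\gamma})$. The consumption of $E_1$ by the other species is part of the remainder. In particular, $\Lambda$ and $\theta$ enter \eqref{eq:fE}--\eqref{eq:fA} only through the constants in the remainders, which lets us choose them late.

\subsection{Barriers}

Consider an interval $[t_-,t_+]\subset[0,2T]$ and a gauge with $c/N\le g\le C$, $|\partial_tg|\le C$, and $|\partial_xg|^2\le Cg$. A \emph{barrier} is an inequality $\ell\le b$ (sign $+$) or $\ell\ge b$ (sign $-$). Here $\ell$ is a concentration or one of the $\Sigma_j$, with reaction term $f_\ell$ and heat operator $L_\ell$. The function $b$ is comparable to a power of $g$, is Lipschitz in $t$, and satisfies
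\[
 |\partial_tb|\le Cb/g,\qquad|\partial_x^jb|\le Cb/g^{j/2}\quad(j\le4).
\]
Given a finite list of barriers and $\eps>0$, we call a nonnegative state \emph{admissible} at $(t,x)$ if it satisfies \eqref{eq:H} and $(\ell/b)^{\pm1}\le1+\eps$ for every barrier. It \emph{touches} a barrier if, in addition, $(\ell/b)^{\pm1}\ge(1+\eps)^{-1}$ for that barrier.

\begin{lemma}[Barrier lemma]\label{lem:barrier}
Assume \eqref{eq:sigma}. Suppose that there are $\eps,g_0,\mu>0$ with the following two properties for large $N$.
\begin{itemize}
\item[(a)] Admissibility bounds each concentration by a constant times a power of $g$. These bounds and all $b$ are at least $|\sigma|^{3/2}$, and the bounds are at most $CN$. For each barrier they give $\ell\le Cb$, and they bound every monomial flux that changes $\ell$ by $Cb/g^2$.
\item[(b)] Where $g\le g_0$, an admissible state touching a barrier satisfies
$\pm(L_\ell b-f_\ell)\ge\mu b/g$.
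\end{itemize}
Then there is $T_0>0$, depending only on the constants, with the following property for $T\le T_0$ and large $N$. A trajectory that satisfies \eqref{eq:H} on $[t_-,t_+]$, and $(\ell/b)^{\pm1}\le1-N^{-2}$ at $t_-$ for all barriers, is admissible on $[t_-,t_+]$.
\end{lemma}

The proof is in Appendix~\ref{app:barrier}. For both lists below, (a) follows from \eqref{eq:sizes} and the same count of powers as above. The smallest bound is of order $g^{m'}\ge c|\sigma|^{m'/m}$, and the fluxes are at most $Cbg^{-1-1/p}$. It remains to verify (b). In doing so we may decrease $\eps\le1/10$ and $g_0$, and increase $N$, after all other constants have been fixed.

\subsection{Before the neck}\label{ss:before}

For $0\le t\le T-\rho$ we take $g=h\ge c\rho$. Let $S=B_3$ if $\sigma>0$, and $S=A_3$ if $\sigma<0$. The barriers are
\begin{equation}\label{eq:box1}
\begin{gathered}
 e_i\le E_i\le Mh^{-\gamma},\qquad(1-\sqrt{\eps_2})\,r\le R\le(1+\sqrt{\eps_2})\,r,\\
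 \Sigma_j\le(w_j^2+\eps_2^2h^{2d_j})^{1/2}\quad(j=1,2),\qquad S\le h^{m'},\qquad\theta/12\le Z\le\bar Z .
\end{gathered}
\end{equation}
Here $\bar Z=\theta/3$ if $\sigma<0$, and $\bar Z$ is a large constant if $\sigma>0$. For large $M$ the datum \eqref{eq:data} satisfies \eqref{eq:box1} strictly.

Consider an admissible state. We have $N^{-3/2}=o(h)$, $|\sigma|\le(C\eps_2h)^m$, and $\Sigma_3\le|W_3|+2S\le2|\sigma|+3h^{m'}$. Together with $\Sigma_j\ge|W_j|$ this gives, for $h\le g_0$,
\begin{equation}\label{eq:read}
 h^{-m}(\Sigma_1^{2m},A_2^m,B_2^m)=z+O(\eps_2),\qquad h^{-m}\Pi=1+O(\eps_2),
\end{equation}
with constants depending only on $m$. In particular, \eqref{eq:sizes} holds for small $\eps_2$. By \eqref{eq:Phi}, \eqref{eq:read}, and the bounds on $R$, we can fix $\eps_2$ so small that $|k_i/k_i^*-1|\le3\eps_1$ and $R^{p-3n-3}\le\frac32h^{(n+1)\gamma-1}$. We also require that $1-\Pi R^{pm}$ is bounded away from zero at the two barriers for $R$, negative at the upper one and positive at the lower one. This is possible because $\sqrt{\eps_2}\gg\eps_2$.

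\emph{The species $R$.} At either barrier, $f_R$ points inwards and has size $r^{p+2}$ by \eqref{eq:fR}. This dominates $Lb=O(r^{p+1})$.

\emph{The species $E_i$.} At the lower barrier, $E_i\le(1+\eps)e_i$ and $E_{\bar\imath}\ge e_{\bar\imath}/(1+\eps)$. Hence (b) follows from \eqref{eq:fE} and the choice of $\eps_1$. At the upper barrier,
\[
 f_{E_i}-L_ib\le\big(CM^{n+1}-c\,\eps_1M^{n+2}\big)h^{-1-\gamma}+O(r^{p+2}),
\]
with $c,C$ independent of $M$. We fix $M$ large.

\emph{The pairs $j=1,2$.} At the barrier, $4A_jB_j=\Sigma_j^2-W_j^2\ge\frac12\eps_2^2h^{2d_j}$. By \eqref{eq:fA}, $f_{\Sigma_j}\le-ch^{d_j-1-1/p}$. This dominates $Lb=O(h^{d_j-1})$.

\emph{The third pair.} By \eqref{eq:H}, the partner of $S$ is at least $S-\frac14h^{m'}$. At the barrier we therefore have
\[
 f_S\le-ch^{2m'-m-1-1/p}=-ch^{m'-1-1/(2p)},
\]
which dominates $Lb=O(h^{m'-1})$.

\emph{The species $Z$.} The prefactor in \eqref{eq:fZ} is comparable to $1/h$. The bracket is positive near $Z=\theta/12$. Since $A_3R^{pm}\le C$, it is negative near a large $\bar Z$. If $\sigma<0$, then $A_3R^{pm}\le Ch^{1/(2p)}$. The bracket is then negative near $Z=\theta/3$, because $\frac18+\frac19<\frac13$.

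This verifies (b) for the list \eqref{eq:box1}.

\subsection{In and after the neck}\label{ss:after}

For $t\ge T-\rho$ put
\[
 \vartheta=t-T+2\rho\ge\rho,\qquad g=\vartheta+\eps_3s\asymp H .
\]
We fix $\eps_3\in(0,1)$ so small that, for $\frac12\le d\le m+1$,
\begin{equation}\label{eq:gd}
 Lg^d=d\,g^{d-1}\Big(1-\eps_3s''-(d-1)\eps_3^2\frac{(s')^2}g\Big)\ge\frac d2\,g^{d-1}.
\end{equation}
We introduce the barriers one after another. Each constant is also chosen so that its barrier holds strictly at $t=T-\rho$. This is possible by Section~\ref{ss:before}, since $g\asymp h$ at that time.

\emph{The pairs.} We impose $\Sigma_j\le C_1g^{d_j}$ for $j=1,2,3$. If $\sigma<0$, we also impose $A_3\le C_1g^{m'}$. Condition (b) follows from \eqref{eq:gd}, since $f_{A_j}\le O(g^{2m-2})$.

These barriers give $\Pi\le Cg^m$. Conversely, \eqref{eq:H} and \eqref{eq:sigma} give
\[
 \Pi\ge|W_1|^{2m}+|W_2|^m+|W_3|\ge c(h^m+|\sigma|)\ge c\,g^m .
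\]
Indeed, the first two terms are at least $ch^m-CN^{-3m/2}$, and either $h^{m'}\ge|\sigma|$ or $|W_3|\ge\frac34|\sigma|$. This lower bound on $\Pi$ is what stops the blow-up.

\emph{The species $R$.} We impose $r/C_2\le R\le C_2r$. For large $C_2$ we have $\Pi R^{pm}\ge2$ at the upper barrier and $\Pi R^{pm}\le\frac12$ at the lower one. Then (b) follows from \eqref{eq:fR} as before.

\emph{Upper bounds for $E_i$.} We impose $E_i\le C_3g^{-\gamma}$. As before, the third term in \eqref{eq:fE} gives (b) for large $C_3$.

\emph{A lower bound for $E_1$.} The bounds imposed so far imply $f_{E_1}\ge-C_4E_1/g+O(r^{p+2})$. Let $Y=\vartheta/(\vartheta+s)$ and $b=c_1(\vartheta+s)^{-\gamma}e^{-\lambda Y}$. Differentiation gives
\[
 (\vartheta+s)\frac{Lb}b=-\lambda\big[1-7Y+8Y^2-8\gamma Y(1-Y)\big]-4\lambda^2Y^2(1-Y)+O(1)+O(\lambda^2s).
\]
The square bracket equals $1$ at $Y=0$ and $2$ at $Y=1$. So for large $\lambda$, the first two terms add up to at most $-\lambda/2$ on $[0,1]$. Thus $E_1\ge b$ satisfies (b) for large $\lambda$. We then choose $c_1$ small.

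\emph{Upper bounds for $Z$.} We impose $Z\le\theta/2$ if $\sigma<0$, and $Z\le C_5$ with $C_5$ large if $\sigma>0$. Condition (b) follows as in Section~\ref{ss:before}, now from $\frac18+\frac14<\frac12$.

\emph{The front.} Let $\sigma>0$. The prefactor $k=\Lambda E_1R^{p-3}$ in \eqref{eq:fZ} satisfies
\[
 \Lambda/(C_6g)\le k\le C_6\Lambda/g,
\]
where $C_6$ does not depend on $\Lambda$ or $\theta$. We will choose $\Lambda$ large, and then $\theta\le\min\{1/20,\,1/(2C_6\Lambda)\}$. Put
\[
 y=s/\vartheta,\qquad\psi=e^{-y},\qquad a(t)=\tfrac12\min\{1,(t-T+\rho)/\rho\},
\]
and impose
\begin{equation}\label{eq:front}
 Z\ge b:=\theta/16+a\psi .
\end{equation}
This holds strictly at $t=T-\rho$, where $a=0$. For $s\le1$,
\[
 L\psi=\big(2-s-(3-s)y\big)\psi/\vartheta\le\big(3\cdot\mathbf 1_{y\le2}-1\big)\psi/\vartheta .
\]
A touching state has $Z\le0.6$. So the bracket in \eqref{eq:fZ} is at least
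\[
 \theta^2/20+(a\psi)^2/4+A_3R^{pm}-2\theta a\psi .
\]
Since $2\theta k\le1/g\le1/\vartheta$, we obtain
\begin{equation}\label{eq:frontineq}
 f_Z-Lb\ge k\big(\theta^2/20+(a\psi)^2/4+A_3R^{pm}\big)-a'\psi-3\cdot\mathbf 1_{y\le2}\,a\psi/\vartheta .
\end{equation}

For $t>T$ we have $a=\frac12$ and $a'=0$. Where $y\le2$, we have $g\le3\vartheta$ and $a\psi\ge e^{-2}/2$. Hence $k(a\psi)^2/4$ absorbs the negative term if $\Lambda$ is large.

For $t\le T$ we have $\rho\le\vartheta\le2\rho$. The negative terms are at most
\[
 3\psi/\vartheta\le C(\rho/g)^m/g .
\]
Where $h^{m'}\le\sigma$, hypothesis \eqref{eq:H} gives $A_3\ge W_3\ge\frac34\sigma$, and hence $A_3R^{pm}\ge c(\rho/g)^m$. The term $kA_3R^{pm}$ then absorbs the negative terms if $\Lambda$ is large. Where $h^{m'}>\sigma$, we have $\rho/g\le C\sigma^{1/m-1/m'}\to0$. There the negative terms are at most $k\theta^2/40$ for large $N$.

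In all cases, the right-hand side of \eqref{eq:frontineq} is at least $k\theta^2/40$. This is (b).

\begin{proof}[Proof of Proposition~\ref{prop:sign}]
Take $T$ small enough for Lemma~\ref{lem:barrier} to apply to both lists, and apply it to the two parts of $[0,t_1]$ in turn. Admissibility gives \eqref{eq:sizes}, and hence \eqref{eq:bounds}. If $\sigma<0$, it gives $Z\le\theta\le1/20$. If $\sigma>0$ and $|x|^2\le t-T$, then $a=\frac12$ and $y\le1$. Thus \eqref{eq:front} gives $Z\ge(2e(1+\eps))^{-1}\ge1/7$.
\end{proof}

\section{Proof of non-convergence}\label{s:nonconv}

From now on $T$ is fixed, and constants may depend on it.

\subsection{Compactness}

\begin{lemma}[Limit points]\label{lem:limit}
Consider a sequence of trajectories as in Proposition~\ref{prop:sign}, with a common $t_1$. Suppose that they satisfy Duhamel's formula for \eqref{eq:lattice} up to an error that tends to zero uniformly. Then a subsequence converges in $L^1((0,t_1)\times\T)$. For $t<\min\{t_1,T\}$ the limit is the classical solution, and it satisfies $E_1\ge h^{-\gamma}/C_*$. If $t_1=2T$ and $\sigma$ has a constant sign $\pm$, the limit belongs to $\cU^\pm$.
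\end{lemma}

\begin{proof}
By \eqref{eq:bounds}, $|f(u^N)|\le Ch^{-1-\gamma}$. This function lies in $L^q$ for some $q>1$, because $\gamma\le\frac14$ and $|\{h\le\varrho\}|\le C\varrho^{3/2}$. The lattice heat kernels converge in $L^1$ of space-time to the continuous ones. Hence Duhamel's formula gives a subsequence that converges in $L^1$ and almost everywhere.

By dominated convergence, all monomial fluxes converge in $L^1$. So the limit $u$ is a mild solution, and $u\le C_*h^{-\gamma}$. It is locally bounded away from $(T,0)$, hence continuous there, and smooth for $t>0$. It is positive there by the strong maximum principle, since $f_i\ge-Cu_i$ on bounded sets. The bounds on $E_1$ and $Z$ pass to the limit.

It remains to prove \eqref{eq:EDB}. Let $\mathsf e_i=u_i\log u_i-u_i+1$. Away from $(T,0)$, the function $\sum_i(\delta_i\partial_x^2-\partial_t)\mathsf e_i$ is the nonnegative integrand of $\mathcal P$. Test this identity with $\chi(h/\varrho)$, where $\chi$ is smooth and increases from $0$ on $[0,1]$ to $1$ on $[2,\infty)$. The terms with derivatives of the cutoff are $O(\varrho^{1/2-\gamma}|\log\varrho|)$. Now let $\varrho\to0$. Dominated convergence applies to $\mathcal E$, and monotone convergence to $\mathcal P$.
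\end{proof}

\subsection{The lattice system}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
\textbf{Step 1 (The datum).} Let $a=m-4$ and
\[
 \phi(x)=\eps_4\Big(\sum_{q\ne0}(-1)^qq^{-a}e^{iqx}+\sum_{q=0}^mb_q\cos qx\Big)\in C^{m-6}(\T).
\]
Let $w_3$ be the heat solution with datum $\phi$. It is even in $x$. Solving a Vandermonde system, we choose the $b_q$ such that $\partial_x^{2j}w_3(T,0)=0$ for $0\le j\le m$. Taylor's formula and the heat equation then give
\begin{equation}\label{eq:flat}
 |\partial_x^jw_3|\le C_j\,\eps_4\,h^{(m+1-j/2)^+}\qquad\text{for }t\ge T/2 .
\end{equation}
We take $\eps_4>0$ so small that $\|\phi\|_\infty\le h^{m'}/8$ for $t\le T/2$, and use the datum \eqref{eq:data}.

\textbf{Step 2 (Aliasing).} Each $W_j$ solves the lattice heat equation. For $j=1,2$ this gives $W_j=w_j+O(N^{-2})$.

Let $\operatorname{sinc}\xi=\sin\xi/\xi$. For $-N/2<q\le N/2$ and $j\ne0$, the average of $e^{i(q+jN)x}$ over the cell $k$ is
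\[
 \frac q{q+jN}\operatorname{sinc}(\pi q/N)\,e^{iqx_k}.
\]
Therefore
\begin{equation}\label{eq:fourier}
 W_3(t,x_k)=\sum_{-N/2<q\le N/2}M_N(t,q)\,e^{iqx_k}\Big(\hat\phi(q)+\sum_{j\ne0}\frac{q\,\hat\phi(q+jN)}{q+jN}\Big),
\end{equation}
where $M_N(t,q)=\operatorname{sinc}(\pi q/N)\exp\big(-tq^2\operatorname{sinc}^2(\pi q/N)\big)$.

Let $t\ge T/2$. Taylor expansion in $N^{-2}$ gives
\[
 M_N(t,q)=e^{-q^2t}\sum_{i\le m/2}N^{-2i}\pi_i(t,q)+O\big(N^{-m-2}e^{-q^2t/10}\big),
\]
where $\pi_0=1$ and $\pi_i$ is a polynomial in $q$ of degree at most $4i$. By \eqref{eq:flat}, the terms $\hat\phi(q)$ in \eqref{eq:fourier} thus contribute $O\big(\eps_4(h+1/N)^{m+1}\big)$.

In the sum over $j$ we pair $j$ with $-j$. Since $a$ is even, this sum equals
\[
 -2(a+1)\eps_4(-1)^qq^2\zeta_NN^{-a-2}+O(\eps_4q^4N^{-a-4}),\qquad\zeta_N=\sum_{j\ge1}(-1)^{jN}j^{-a-2}.
\]
The number $\zeta_N$ has the sign $(-1)^N$, and $|\zeta_N|\ge\frac12$. So these terms contribute
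\[
 2(a+1)\eps_4\zeta_NN^{2-m}\big(\Theta(t,x_k)+O(N^{-2})\big),\qquad\Theta=\partial_t\sum_q(-1)^qe^{-q^2t+iqx}.
\]
By Poisson summation,
\[
 \sum_q(-1)^qe^{-q^2t}=\sqrt{\pi/t}\,\sum_{j\in\mathbb Z}e^{-\pi^2(2j+1)^2/(4t)}.
\]
Each term on the right has a positive derivative for $t\le1$. Hence $\Theta(T,0)>0$.

\textbf{Step 3 (Conclusion).} Put $\sigma=2(a+1)\eps_4\zeta_NN^{2-m}\Theta(T,0)$. It satisfies \eqref{eq:sigma} for large $N$ and has the sign $(-1)^N$. For $t\ge T/2$, Step 2 gives
\[
 |W_3-\sigma|\le C\eps_4h^{m+1}+C|\sigma|\big(\sqrt h+1/N\big),
\]
with $C$ independent of $\eps_4$. For small $\eps_4$ the first term is at most $h^{m'}/8$. The second is at most $|\sigma|/8$ where $h$ is below a fixed constant, and it is $o(h^{m'})$ elsewhere. For $t\le T/2$ we have $|W_3|\le\|\phi\|_\infty\le h^{m'}/8$ and $\sigma=o(h^{m'})$.

Thus \eqref{eq:H} holds on $[0,2T]$ for large $N$. Proposition~\ref{prop:sign} and Lemma~\ref{lem:limit} give the theorem.
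\end{proof}

\subsection{The master equation}

Let $G_t$ be the density of the lattice heat kernel. We use the standard bounds
\begin{equation}\label{eq:kernel}
 \big\|\,|x|^a\nabla_N^jG_t\big\|_{L^2}\le C_{a,j}(t+N^{-2})^{(a-j)/2-1/4}\qquad(0\le t\le2,\ a,j\in\mathbb N_0).
\end{equation}
They follow from Plancherel's identity on the infinite lattice and periodization.

We also use the Bernstein inequality \cite[Lem.~2.1]{vdG95}. A martingale starting at zero, with jumps at most $J$ and predictable variation at most $v$, satisfies
\begin{equation}\label{eq:Bernstein}
 \mathbb P(|\mathsf M|\ge b)\le2\exp\big(-b^2/(2v+2bJ)\big).
\end{equation}
Linear functionals of the centred initial Poisson variables obey the same bound, and we treat them as an initial piece of the martingale.

We apply \eqref{eq:Bernstein} simultaneously at all cells and times. For this we take a union bound over a time grid of mesh $N^{-K}$, with $K$ large. The jump rates will be polynomially bounded. So, with probability tending to one, the fields change by at most $CN/V$ between grid points, which is negligible below.

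\begin{proof}[Proof of Theorem~\ref{thm:master}]
We use the datum \eqref{eq:data} with $\phi=0$, and put $\nu=(2\pi/(NV))^{1/2}\le N^{-25}$. We write ``w.h.p.'' for ``with probability tending to one''. W.h.p., \eqref{eq:clocks} holds and the initial state is within $1/N$ of the cell averages.

\textbf{Step 1 (The linear fields).} Let $t_\dagger$ be the first time at which, in some cell,
\[
 \max\{\Sigma_1,\Sigma_2\}\ge2C_*\qquad\text{or}\qquad\Sigma_3\ge2C_*(h^m+N\nu).
\]
Reactions do not change $W_j$. Hence $\mathrm dW_j=\Delta_NW_j\dd t+\mathrm d\mathsf M_j$, where the martingale $\mathsf M_j$ comes only from jumps between cells. Define
\[
 \hat W_j(t)=G_t*W_j(0)+\int_0^{t\wedge t_\dagger}G_{t-t'}*\mathrm d\mathsf M_j(t').
\]
This equals $W_j(t)$ for $t\le t_\dagger$. For a lattice function $\psi(t',\cdot)$, the martingale $\int\langle\psi,\mathrm d\mathsf M_j\rangle$ has predictable variation
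\begin{equation}\label{eq:QV}
 \nu^2\int\frac{2\pi}N\sum_k|(\nabla_N\psi)_k|^2(\Sigma_{j,k}+\Sigma_{j,k+1})\dd t'.
\end{equation}
The initial term $\langle\psi,W_j(0)\rangle$ has variance $\nu^2\langle\psi^2,\mathbb E\Sigma_j(0)\rangle$. For the heat kernels used here, the jumps are $O(1/V)$.

By \eqref{eq:kernel}, the total variation of this kind for $\hat W_j(t,x)$ is at most $CN\nu^2$. Therefore \eqref{eq:Bernstein} gives, w.h.p. on $[0,2T]\times\T$,
\begin{equation}\label{eq:crude}
 |\hat W_1-w_1|,\ |\hat W_2-w_2|\le N^{-3/2},\qquad|\hat W_3|\le N\nu .
\end{equation}

The same argument applies to the stochastic convolution of each concentration. We stop it when some concentration exceeds $N$ or some monomial flux exceeds $N^2$. Its variation is at most $CN^2\nu^2$, so w.h.p. it is uniformly at most $N^2\nu$. As long as \eqref{eq:bounds} holds, this stopping does not occur. Replacing falling factorials by powers then changes the drift by $o(1)$, by Step 2 of Appendix~\ref{app:barrier}. So the hypothesis on Duhamel's formula in Lemma~\ref{lem:limit} holds w.h.p. whenever Proposition~\ref{prop:sign} applies.

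\textbf{Step 2 (Times before $T$).} Fix $T'<T$. On $[0,T']$ the gauge $h$ is bounded below. So \eqref{eq:crude} implies \eqref{eq:H} on $[0,T'\wedge t_\dagger]$ with the auxiliary value $\sigma=N^{-2}$. The bounds \eqref{eq:bounds} then exclude $t_\dagger\le T'$. By Lemma~\ref{lem:limit}, $u^N$ converges in probability in $L^1((0,T')\times\T)$ to the classical solution. This solution therefore exists on $[0,T)$ and blows up at $T$.

\textbf{Step 3 (The coin).} Define
\[
 \sigma=\hat W_3(T,x_0),
\]
where $x_0=\pi/N$ is the centre of a cell adjacent to $0$. Consider the contribution to $\sigma/\nu$ of the initial state and of the times before $T'$. Its jumps tend to zero. By Step 2 and \eqref{eq:QV}, its variation converges in probability to a constant. By the martingale central limit theorem \cite[Ch.~7]{EtKu86}, it converges in law to a centred Gaussian variable. The limiting variance increases with $T'$, and it is positive because of the initial term.

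By \eqref{eq:kernel} and the definition of $t_\dagger$, the rest of $\sigma/\nu$ has second moment at most
\[
 C\int_0^{T-T'}\Big((t'+N^{-2})^{m-3/2}+N\nu\,(t'+N^{-2})^{-3/2}\Big)\dd t'\le C(T-T')+o(1).
\]
Letting $T'\to T$, we see that $\sigma/\nu$ converges in law to a centred Gaussian variable of positive variance. Hence
\begin{equation}\label{eq:coin}
 \mathbb P(\sigma>0)\to\tfrac12,\qquad\text{and for each $\xi>0$, w.h.p. }\ 4\nu N^{-\xi}\le|\sigma|\le N\nu .
\end{equation}
Since $N^{50}\le V\le N^m$, condition \eqref{eq:sigma} holds w.h.p.

\textbf{Step 4 (Coherence near the singular point).} We show that $\hat W_3$ satisfies the last inequality in \eqref{eq:H} w.h.p. Put
\[
 h_1=(8N\nu)^{1/m'},\qquad h_2=h_1^{1/2}.
\]
Then $1/N\le h_1\le CN^{-24/m'}$. Where $h\ge h_1$, the inequality follows from \eqref{eq:crude}.

Let $h(t,x)\le h_1$. Then $|t-T|\le Ch_1$ and $|x-x_0|\le Ch_1^{1/2}$. We estimate the variation of $\hat W_3(t,x)-\sigma$, splitting the time integral at $T-h_2$.

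For $t'\le T-h_2$, the bounds \eqref{eq:kernel} and the lattice heat equation give
\[
 \big\|\nabla_N\big(G_{t-t'}(x-\cdot)-G_{T-t'}(x_0-\cdot)\big)\big\|_{L^2}\le Ch_1^{1/2}(T-t')^{-5/4}.
\]
Using only $\Sigma_3\le C$, these times and the initial state contribute at most $C\nu^2h_1h_2^{-3/2}=C\nu^2h_1^{1/4}$.

For $t'>T-h_2$ we treat the two kernels separately. Before $t_\dagger$ we have
\[
 \Sigma_3(t',y)\le C\big(h_2^m+|y-x|^{2m}\big),
\]
and likewise with $x_0$ in place of $x$. By \eqref{eq:kernel} and \eqref{eq:QV}, these times contribute at most $C\nu^2Nh_2^m$. Since $h_2^m\le(8N\nu)^{1/3}\le2N^{-8}$, this is at most $C\nu^2N^{-7}$.

The total is thus at most $\nu^2N^{-3\xi}$ for some $\xi\in(0,1)$ and large $N$. By \eqref{eq:Bernstein} and \eqref{eq:coin}, w.h.p.
\[
 |\hat W_3-\sigma|\le\nu N^{-\xi}\le|\sigma|/4\qquad\text{throughout }\{h\le h_1\}.
\]

\textbf{Step 5 (Conclusion).} W.h.p., \eqref{eq:sigma} holds and \eqref{eq:H} holds on $[0,2T\wedge t_\dagger]$. Proposition~\ref{prop:sign} is a pathwise statement, so it applies although $\sigma$ is random and not known at time $0$. Since $|\sigma|\le N\nu$, the bounds \eqref{eq:bounds} exclude $t_\dagger\le2T$. Hence the proposition applies on $[0,2T]$.

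Let $\Omega_N^\pm$ be the event that all the above estimates hold and $\pm\sigma>0$. By \eqref{eq:coin}, $\mathbb P(\Omega_N^\pm)\to\frac12$. Lemma~\ref{lem:limit} applies to every sequence of paths chosen from $\Omega_N^\pm$. Therefore $\dist(u^N,\cU^\pm)\to0$ uniformly on $\Omega_N^\pm$. The sets $\cU^+$ and $\cU^-$ have positive distance, and their elements agree on $[0,T)$. This proves the theorem.
\end{proof}

\appendix
\section{The blow-up profile: Proof of Lemma \ref{lem:profile}}\label{app:profile}

Write $\delta_1=1$, $\delta_2=\delta$, and $Y=\tau/(\tau+s)\in[0,1]$. We have
\[
 (\tau+s)\,\partial_\tau Y=1-Y,\qquad(\tau+s)\,\partial_x^2Y=6Y-8Y^2+O(s).
\]
Since $\delta_1\ne\delta_2$, there are $c_1,c_2$ with $c_1+c_2=10$ and $\delta_1c_1+\delta_2c_2=-1$. The polynomials $Q_i=c_i\big(1-Y+\delta_i(6Y-8Y^2)\big)$ satisfy
\[
 Q_1+Q_2=2+8(1-Y)^2\ge2 .
\]
Define $K_1,K_2$ by $(n+1)K_i-nK_{\bar\imath}=Q_i-\frac12$. Then $K_1+K_2\ge1$ and $K_1-K_2=(Q_1-Q_2)/(2n+1)$. We fix $n$ so large that $K_1,K_2>0$ on $[0,1]$.

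Choose $\eta>0$ with $\eta|c_i|\le\frac12$ for both $i$, and put
\[
 e_i=(\tau+s)^{-\gamma}(1+\eta c_iY),\qquad k_i^*=\eta\,(\tau+s)^{-1-\gamma}K_i(Y)\,e_i^{-n-1}.
\]
Every derivative that falls on $(\tau+s)^{-\gamma}$ produces a factor $\gamma$. Hence
\[
 -L_ie_i=(\tau+s)^{-1-\gamma}\big(\eta Q_i+O(\gamma)+O(s)\big),
\]
uniformly in $\gamma\le1$. The left-hand side of \eqref{eq:profile} thus equals $(\tau+s)^{-1-\gamma}\big(\eta/2+O(\gamma)+O(s)\big)$. It remains to choose $p$ large and even. \qed

\section{Barriers for trajectories: Proof of Lemma \ref{lem:barrier}}\label{app:barrier}

\textbf{Step 1 (The outer region).} Conditions (a) and (b) persist if $\eps$ is decreased, so we may assume $\eps\ll\mu$. Put $\tilde b=e^{\pm\lambda(t-t_-)}b$, and let $T_0$ satisfy $e^{2\lambda T_0}\le1+\eps/2$. Then every admissible state touching a barrier satisfies
\begin{equation}\label{eq:inward}
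 \pm(L_\ell\tilde b-f_\ell)\ge\tfrac\mu2\,b/g .
\end{equation}
For $g\le g_0$ this follows from (b) and $|L_\ell b|\le Cb/g$. For $g>g_0$ we have $|L_\ell b|+|f_\ell|+b/g\le Cb$, so \eqref{eq:inward} holds if $\lambda$ is large.

\textbf{Step 2 (The noise).} Since $g\ge c/N$, the functions $b$ and $g$ change by a relative amount $o(1)$ between neighbouring cells and over times $N^{-2}$. Consider a path of the master equation, as long as it is admissible.

By (a) and \eqref{eq:sigma}, all $b$ and all upper bounds for the concentrations are at least $N^{10}/V$. Replacing falling factorials by powers therefore changes the drift of $\ell$ by at most $CN^{-10}b/g^2\le CN^{-8}b$.

The channels that change $\ell$ in a given cell have total rate at most $CVN^2b$. By \eqref{eq:clocks}, over any time interval of length at most $N^{-2}$, the increment of $\ell$ differs from its integrated drift by at most
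\begin{equation}\label{eq:noise}
 CN^{1/2}\big(1+\sqrt{Vb}\,\big)/V\le CN^{-4}b .
\end{equation}
For solutions of \eqref{eq:lattice} both errors vanish.

\textbf{Step 3 (No crossing).} Suppose that $t_*$ is the first time at which some $\ell$ reaches or passes $\tilde b$, say in the cell $k$. We treat an upper barrier; a lower one is handled in the same way with signs reversed. Let $t'$ be the larger of $t_*-N^{-2}$ and the supremum of the times before $t_*$ at which $\ell_k\le(1-N^{-3})\tilde b$. Such times exist by the assumption at $t_-$.

On $(t',t_*)$ all states are admissible, and the state in the cell $k$ touches the barrier. Moreover, $\ell\le\tilde b$ in the neighbouring cells. Hence
\[
 (\Delta_N\ell)_k\le(\Delta_N\tilde b)_k+Cb/N\le\partial_x^2\tilde b+C\frac b{N^2g^2}+C\frac bN\le\partial_x^2\tilde b+C\frac b{Ng}.
\]
By \eqref{eq:inward}, the drift of $\ell_k-\tilde b$ is at most $-\mu b/(4g)\le-cb$ for large $N$. With \eqref{eq:noise} we obtain
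\[
 0\le(\ell_k-\tilde b)(t_*)\le(\ell_k-\tilde b)(t')-cb\,(t_*-t')+CN^{-4}b .
\]
There are two cases. If $t_*-t'=N^{-2}$, the first term on the right is nonpositive and the second is $-cN^{-2}b$. Otherwise the first term is at most $-N^{-3}\tilde b+C/V\le-cN^{-3}b$. In both cases the right-hand side is negative for large $N$, a contradiction. So no $\ell$ reaches $\tilde b$, and the trajectory is admissible. \qed

\end{document}
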